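\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}\ }

\newtheorem{teo}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Assumption}{A}
\numberwithin{equation}{section}

\begin{document}

\title{Stable singularities and the failure of generic regularity for the Isaacs equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that generic regularity fails for uniformly elliptic Isaacs equations in every dimension $d\geq5$. There is a nonempty open set of coefficients, source terms and boundary data for which no solution is classical. Moreover, for every $\gamma>0$ and all sufficiently large $d$, there is such an open set for which no solution is of class $\mathcal C^{1,\gamma}$. The same holds for real analytic, rotationally invariant equations $F(D^2u)=0$. The proof combines a spectral analysis at a singular profile with an approximation method and a degree argument.
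\end{abstract}

\section{Introduction}

We study the singularities of viscosity solutions to the Isaacs equation
\begin{equation}\label{isaacs}
\sup_{\alpha\in\mathcal A}\inf_{\beta\in\mathcal B}\,\tr\left(A_{\alpha,\beta}(z)D^2u\right)=f\qquad\text{in }B_1\subset\R^d,
\end{equation}
where the matrices $A_{\alpha,\beta}$ are continuous and uniformly elliptic and $f$ is continuous. We show that singularities can survive every small perturbation of the problem.

Equation \eqref{isaacs} governs the values of two-player, zero-sum stochastic differential games \cite{FS}. It is also the model for nonconvex fully nonlinear equations. With constant coefficients and $f=0$, its solutions are of class $\mathcal C^{1,\gamma}$ for a small universal $\gamma$; see \cite{CC}.

Better regularity is known under further structure. It holds for convex operators by the Evans--Krylov theorem, and for the minimum of a convex and a concave operator by \cite{CC03}. In \cite{Pim}, Pimentel obtains estimates in $W^{2,p}$, $\mathcal C^{1,\mathrm{Log\text{-}Lip}}$ and $\mathcal C^{2,\gamma}$ when the coefficients are close to those of a Bellman operator. His argument, which follows the method of \cite{Caf}, shows that regularity passes from one equation to its neighbors.

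In general, solutions are not classical. The first examples are due to Nadirashvili and Vl\u adu\c t \cite{NV07,NV11}, and five-dimensional ones appear in \cite{NTV,NV13}. Chu has recently found further families of singular solutions \cite{Chu2,Chu3}, as well as large singular sets \cite{Chu1}. In the positive direction, the singular set is small when the operator is of class $\mathcal C^1$ \cite{Sav,ASS}; see \cite{GH,ST} for nondifferentiable operators. Every solution is a limit of partially regular solutions of nearby equations \cite{PPR}, and also of classical solutions of nonlocal equations \cite{CS}.

These results leave open whether singularities are exceptional. In the examples above, the singular function is chosen first and the operator is fitted to it, so one may hope that a small change of the data restores smoothness. This is what happens for area-minimizing hypersurfaces in the first dimensions where singularities occur \cite{HS,CMS}, and for the obstacle problem in low dimensions \cite{FRS}. We prove that it does not happen for \eqref{isaacs}. To our knowledge, these are the first singularities of a uniformly elliptic equation $F(D^2u)=0$ shown to persist under arbitrary small perturbations of the boundary data.

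For integers $k\geq1$ set
\[
d_k:=k(2k+3),\qquad \gamma_k:=\frac{3}{k(2k+5)}.
\]
The first pairs $(d_k,\gamma_k)$ are $(5,\frac37)$, $(14,\frac16)$ and $(27,\frac1{11})$, and $\gamma_k<3/d_k$ for every $k$.

\begin{teo}[Failure of generic regularity]\label{main1}
Let $d\geq d_k$, $\gamma_k<\gamma<1$ and $p=d/(1-\gamma)$. There exist finite sets $\mathcal A$ and $\mathcal B$, positive definite matrices $\overline A_{\alpha,\beta}$, a function $\varphi\in\mathcal C(\partial B_1)$ and $\varepsilon>0$ with the following property. If $u\in\mathcal C(\overline B_1)$ is a viscosity solution to \eqref{isaacs} and
\[
\sup_{\alpha,\beta,z}\left|A_{\alpha,\beta}(z)-\overline A_{\alpha,\beta}\right|+\|f\|_{L^p(B_1)}+\|u-\varphi\|_{L^\infty(\partial B_1)}\leq\varepsilon,
\]
then $u\notin\mathcal C^{1,\gamma}(B_{1/2})$. In particular, $u\notin W^{2,p}(B_{1/2})$.
\end{teo}

These Dirichlet problems do have viscosity solutions \cite{CKLS}. The smallness regime is of the kind used in \cite{Pim}, but here it transmits a singularity. Since $\gamma_k\to0$, no H\"older exponent for the gradient is valid in all dimensions, even for generic problems.

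Theorem \ref{main1} follows from a more precise statement. A \emph{Hessian operator} is one that depends only on the eigenvalues of its argument.

\begin{teo}[Stable singularities]\label{main2}
Suppose that Assumption A\ref{A1} of Section \ref{sec_assumptions} holds, and let $\sigma>0$. There exist a uniformly elliptic Hessian operator $F$, positively homogeneous of degree one, a function $\varphi\in\mathcal C(\partial B_1)$ and constants $\varepsilon,C>0$ with the following property. If $u$ satisfies the smallness regime A\ref{A2}, then the set of points $z_0\in B_{1/2}$ such that
\begin{equation}\label{rate}
C^{-1}r^{a+\sigma}\leq\inf_{\ell\text{ affine}}\|u-\ell\|_{L^\infty(B_r(z_0))}\leq Cr^{a-\sigma}\qquad\text{for all }0<r<\tfrac12
\end{equation}
has positive $(d-d_k)$-dimensional Hausdorff measure. In particular, it is not empty.
\end{teo}

Here $a\in(1,2)$ is the degree of the singular profile, and $a-1$ can be taken arbitrarily close to $\gamma_k$. Smoothness of the operator does not remove the phenomenon, and there is a Lavrentiev-type gap for the residual.

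\begin{Corollary}[Analytic operators]\label{cor}
Let $d$, $\gamma$ and $p$ be as in Theorem \ref{main1}. There exist a real analytic, uniformly elliptic Hessian operator $\widetilde F$, a nonempty open set $\mathcal O\subset\mathcal C(\partial B_1)$ and $\varepsilon>0$ such that:
\begin{enumerate}
\item no viscosity solution to $\widetilde F(D^2u)=0$ with boundary values in $\mathcal O$ belongs to $\mathcal C^{1,\gamma}(B_{1/2})$;
\item every $v\in W^{2,p}(B_1)$ with boundary values in $\mathcal O$ satisfies
\[
\|\widetilde F(D^2v)\|_{L^p(B_1)}\geq\varepsilon.
\]
\end{enumerate}
\end{Corollary}

The proof starts from the singular function $U$ of \cite{NTV,NV13}. This function solves many equations, and its stability depends on which one is chosen. We choose an operator whose linearization at $U$ concentrates near the cone $\{U=0\}$. Its low spectrum is then governed by a symmetric top on $SO(3)$, which can be diagonalized explicitly. Apart from affine functions, there are exactly $d_k$ unstable modes. When $k=1$, all of them are translations. When $k\geq2$, we turn the others into translations in the additional variables, by a suitable choice of boundary data. A degree argument then locates a point at which all unstable modes are absent at every scale.

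Several ingredients are borrowed. The profile $U$, and the fact that it solves some elliptic Hessian equation, come from \cite{NTV,NV13}. The coordinates of Section \ref{sec_elem} are those of Bohr's collective model \cite{Bohr}. The analysis of a conical singularity through its Jacobi fields goes back to \cite{AA,CHS}. Topological selection of unstable modes is Wa\.zewski's principle, used for blow-up problems in \cite{BK,MZ}.

The paper is organized as follows. Section \ref{sec_prelim} contains preliminary material and the assumptions. We construct the operator in Section \ref{sec_operator} and study the linearized equation in Section \ref{sec_linear}. The main results are proved in Section \ref{sec_nonlinear}.

\section{Preliminaries and main assumptions}\label{sec_prelim}

\subsection{Elementary notions}\label{sec_elem}

We write $|M|$ for the Frobenius norm of a symmetric matrix and $e_1(M)\leq\dots\leq e_d(M)$ for its eigenvalues. The supremum norm on $\overline B_r$ is $\|\cdot\|_r$. An operator $F$ is $(\lambda,\Lambda)$-elliptic if
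\[
\lambda\tr P\leq F(M+P)-F(M)\leq\Lambda\tr P\qquad\text{whenever }P\geq0.
\]
Pucci's operators are denoted by $\mathcal M^\pm$. The class $S$ consists of the continuous functions with $\mathcal M^-(D^2v)\leq0\leq\mathcal M^+(D^2v)$ in the viscosity sense. We enlarge the ellipticity constants of $S$ by fixed factors without comment.

We use the following facts from \cite{CC}: the Aleksandrov--Bakelman--Pucci (ABP) estimate (Theorem 3.2), the interior and global continuity estimates (Propositions 4.10 and 4.14), and the fact that the difference of two solutions to $F(D^2u)=0$ belongs to $S$ (Theorem 5.3).

Write $z=(x,y)\in\R^5\times\R^{d-5}$, and call $\{x=0\}$ the \emph{axis}. We identify $\R^5$ with the traceless symmetric $3\times3$ matrices, with rows indexed by $0,1,2$. Every $x\ne0$ has the form
\[
x=r\,O\Delta(\theta)O^T,\qquad \Delta(\theta):=\sqrt{\tfrac23}\,\diag(\cos\theta_0,\cos\theta_1,\cos\theta_2),\qquad\theta_j:=\theta+\tfrac{2\pi j}3,
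\]
with $r=|x|$, $O\in SO(3)$ and $\theta\in[0,\pi/3]$. For $0<\theta<\pi/3$, the rotation $O$ is unique modulo the group $V$ of four diagonal rotations. The volume element of $S^4$ is a multiple of $\sin3\theta\,d\theta\,dO$.

The matrices $O\Delta O^T$ and $O\Delta'O^T$ span a plane $\mathcal F$, on which $(r,\theta)$ are polar coordinates. Together with
\[
E_j:=\tfrac1{\sqrt2}\left(o_i\otimes o_l+o_l\otimes o_i\right),\qquad\{i,j,l\}=\{0,1,2\},
\]
where $o_i$ are the columns of $O$, they form an orthonormal frame of $\R^5$.

Let $J_j$ be the generator of rotations about the $j$-th coordinate axis of $\R^3$. We regard it also as a left-invariant vector field on $SO(3)$. At $t=0$, the curve $t\mapsto Oe^{tJ_j}\Delta e^{-tJ_j}O^T$ has velocity $\pm2\sin\theta_j\,E_j$ and acceleration $-4\sin\theta_j\,O(\sin\theta_j\,\Delta+\cos\theta_j\,\Delta')O^T$. Hence
\begin{equation}\label{hessE}
r^2D^2w(E_j,E_j)=rw_r+\cot\theta_j\,w_\theta+\frac{J_j^2w}{4\sin^2\theta_j}.
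\end{equation}

For $1<a<2$, the singular profile is
\[
U(x,y):=\sqrt6\,\frac{\tr x^3}{|x|^{3-a}}=r^ag(\theta),\qquad g(\theta):=\cos3\theta.
\]
It belongs to $\mathcal C^1(\R^d)$, and $\sqrt6\tr x^3$ is the Cartan isoparametric cubic. Invariance under $V$ makes $D^2U$ block diagonal in our frame, and \eqref{hessE} gives
\begin{equation}\label{hessU}
r^{2-a}D^2U=\begin{pmatrix}a(a-1)g&(a-1)g'\\(a-1)g'&(a-9)g\end{pmatrix}\oplus\diag(\kappa_0,\kappa_1,\kappa_2)\oplus0,
\end{equation}
where
\[
\kappa_j=ag+g'\cot\theta_j=(a-3)g-6\cos\theta_j.
\]

We quote two results. The first is the main theorem of \cite{NV13}.

\begin{Lemma}[Nadirashvili--Vl\u adu\c t]\label{NV}
Let $d=5$ and $1<a<2$. Then $U$ is a viscosity solution to a uniformly elliptic Hessian equation $F(D^2U)=0$ in $B_1$.
\end{Lemma}

The second is the asymptotic expansion on a cylinder; see \cite{Kon} and \cite[Chapters 5 and 6]{KMR}.

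\begin{Lemma}[Kondrat'ev]\label{Kon}
Let $\mathcal P=\partial_t^2+c\,\partial_t-\mathcal L$ be elliptic on $\R\times S^4$, with smooth real coefficients independent of $t$. Call $\tau\in\mathbb C$ an \emph{exponent} if $\tau^2+c\tau-\mathcal L$ has a nontrivial kernel on $S^4$. Every vertical strip contains finitely many exponents.

Let $\tau_1<\tau_2$ be numbers that are not real parts of exponents. Suppose that $e^{-\tau_1t}w\in W^{2,2}$ and $e^{-\tau_2t}\mathcal Pw\in L^2$. Then $w=w_0+w_1$, where $e^{-\tau_2t}w_1\in W^{2,2}$ and $w_0$ is a finite sum of solutions of the form $e^{\tau t}\sum_jt^j\psi_j$ with $\tau_1<\operatorname{Re}\tau<\tau_2$. Both terms are controlled by the two weighted $L^2$ norms of $\mathcal Pw$.
\end{Lemma}

\subsection{Principal assumptions}\label{sec_assumptions}

\begin{Assumption}[Range of the parameters]\label{A1}
With the convention $\gamma_0:=1$, we suppose that
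\[
k\geq1,\qquad d\geq d_k,\qquad\gamma_k<a-1<\gamma_{k-1},\qquad p>\frac d{2-a}.
\]
\end{Assumption}

This assumption is in force throughout Sections \ref{sec_operator}--\ref{sec_nonlinear}.

\begin{Definition}[Approximate solutions]
Given $F$ and $\delta>0$, we write $v\in S_\delta(B_R)$ if $v\in\mathcal C(\overline B_R)$ and
\[
F(D^2v)+\delta|D^2v|\geq-f,\qquad F(D^2v)-\delta|D^2v|\leq f\qquad\text{in }B_R
\]
in the viscosity sense, for some continuous $f\geq0$ with $\|f\|_{L^p(B_R)}\leq\delta$.
\end{Definition}

\begin{Assumption}[Smallness regime]\label{A2}
We suppose that $u\in S_\varepsilon(B_1)$ and that $|u-\varphi|\leq\varepsilon$ on $\partial B_1$.
\end{Assumption}

\section{Construction of the operator}\label{sec_operator}

We first prescribe the linearization. Fix a smooth function $0\leq\chi\leq1$, compactly supported in $(0,\pi/3)$ and equal to $1$ on $[\frac1{10},\frac\pi3-\frac1{10}]$. For a large parameter $N$, set
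\[
\nu:=1+N\chi(\theta),\qquad b:=\frac{(3-a)(3+a+3\nu)}a,\qquad c_j:=\nu-\frac{4b}3\sin^2\theta_j\cos2\theta_j.
\]
Let $A(x)$ be the $d\times d$ matrix that is the identity on $\mathcal F\times\R^{d-5}$ and satisfies $AE_j=c_jE_j$. We define
\[
Lw:=\tr(A(x)D^2w).
\]
Put $c:=c_0+c_1+c_2$. Trigonometric sums over $j$ vanish unless the frequency is a multiple of three. This gives
\begin{equation}\label{sums}
c=3\nu+b,\qquad\sum_jc_j\cot\theta_j=3\nu\cot3\theta,\qquad\sum_jc_j\sin\theta_j=\frac b2g'.
\end{equation}
By the definition of $b$,
\begin{equation}\label{aac}
a^2+ac=9(1+\nu).
\end{equation}

\begin{Lemma}\label{coeff}
For large $N$, we have $c_j\geq c_*\nu$, with $c_*>0$ independent of $N$ and $\theta$. The matrix $A$ is smooth on $\R^5\setminus\{0\}$ and homogeneous of degree zero. Moreover,
\begin{equation}\label{orth}
(a^2-9)g+\sum_jc_j\kappa_j=0,\qquad(a^2-9)g'+\sum_jc_j\kappa_j'=0.
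\end{equation}
\end{Lemma}

\begin{proof}
Since $\sin^2t\cos2t\leq1/8$,
\[
c_j\geq\nu-\frac b6=\frac{3(a-1)}{2a}\,\nu-\frac{9-a^2}{6a}.
\]
This proves the lower bound where $\chi=1$. Elsewhere, $\theta$ is within $1/10$ of an endpoint. Then one index has $\sin^2\theta_j\leq1/100$, and the other two have $\cos2\theta_j<0$. Since $b\leq14\nu$, we get $c_j\geq\nu/2$.

Smoothness is in question only near $\theta\in\{0,\pi/3\}$, where $\nu=1$ and $b$ is constant. The numbers $\cos2\theta_j$ are the eigenvalues of the matrix $3x^2/r^2-I$. Therefore, in that region,
\[
A=I-\frac b{3r^2}\sum_{i,l}\Big(\frac{3x^2}{r^2}-I\Big)_{il}\,[J_i,x]\otimes[J_l,x],
\]
which is smooth.

Finally, \eqref{sums} gives
\[
\sum_jc_j\kappa_j=(ac-9\nu)g,\qquad\sum_jc_j\kappa_j'=\big((a-3)c+3b\big)g'=(ac-9\nu)g'.
\]
Now \eqref{orth} follows from \eqref{aac}.
\end{proof}

Let $\Gamma$ be the set of matrices $Q^TD^2U(z)Q$, with $Q\in O(d)$ and $z$ off the axis. It is a cone because $a\neq2$.

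The five eigenvalues of the $x$-block in \eqref{hessU} are analytic functions on $[0,\pi/3]$, since the $2\times2$ block has negative determinant. At $\theta=\pi/6$ they equal $\pm3(a-1)$, $\pm3\sqrt3$ and $0$, and none of them vanishes identically. Hence they are distinct and nonzero on an open set $\Theta\subset(0,\pi/3)$ whose complement is finite. Fix compact sets $I_n\subset\Theta$ whose interiors increase to $\Theta$.

\begin{Proposition}\label{operator}
There are Hessian operators $F_n$, positively homogeneous of degree one and $(\lambda,\Lambda)$-elliptic with constants independent of $n$, such that:
\begin{enumerate}
\item $U$ is a viscosity solution to $F_n(D^2U)=0$ in $\R^d$;
\item if $z$ is off the axis and $\theta\in I_n$, then $F_n$ is smooth near $D^2U(z)$ and $DF_n(D^2U(z))=A(x)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We glue a local operator with the right derivative to a global one.

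\step1 \emph{A global operator vanishing on $\Gamma$.} For $d=5$, Lemma \ref{NV} and scaling give a constant $K_0\geq1$ such that
\begin{equation}\label{unordered}
\sum_i\big(e_i(H)-e_i(H')\big)^-\leq K_0\sum_i\big(e_i(H)-e_i(H')\big)^+\qquad\text{for }H,H'\in\Gamma.
\end{equation}
The two sums are the integrals over $t\in\R$ of the negative and positive parts of
\[
\#\{i:e_i(H)>t\}-\#\{i:e_i(H')>t\}.
\]
They do not change when the same number of zero eigenvalues is added to $H$ and $H'$. So \eqref{unordered} holds for every $d\geq5$. Define
\[
F_0(M):=\inf_{H\in\Gamma}\sum_i\Big[K_0\big(e_i(M)-e_i(H)\big)^+-\big(e_i(M)-e_i(H)\big)^-\Big].
\]
By \eqref{unordered}, $F_0=0$ on $\Gamma$. The functions under the infimum are equi-Lipschitz and $(1,K_0)$-elliptic. Thus $F_0$ is finite and $(1,K_0)$-elliptic. It is a homogeneous Hessian operator.

\step2 \emph{A local operator.} At $r=1$ we have
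\[
\tr D^2U=(a-3)(a+6)g,\qquad|D^2U|^2=q_0+q_1g^2,
\]
for constants $q_0=54+18(a-1)^2$ and $q_1$. Hence $\tr D^2U/|D^2U|$ is a strictly monotone function of $\theta$, with nonzero derivative on $(0,\pi/3)$. Inverting it, we obtain a smooth function $\vartheta(M)$ of $\tr M/|M|$ such that $\vartheta(D^2U)=\theta$.

Let $\theta\in\Theta$. The matrices $A$ and $D^2U$ commute. Let $\mathfrak a_i(\theta)$ be the eigenvalue of $A$ on the eigenvector of $D^2U$ that corresponds to $e_i(D^2U)$; it equals $1$ on the kernel of $D^2U$. Set
\[
G(M):=\sum_i\mathfrak a_i(\vartheta(M))\,e_i(M).
\]
This is a homogeneous Hessian operator. It is smooth near every $H\in\Gamma$ with $\vartheta(H)\in\Theta$, because it involves only five simple eigenvalues and the sum of the remaining cluster.

Let $e(\theta)$ be the vector of eigenvalues of $D^2U$ at $r=1$. The identities \eqref{orth} say that $\mathfrak a\cdot e=\mathfrak a\cdot e'=0$. Hence $\mathfrak a'\cdot e=0$ as well. It follows that $G=0$ at these points of $\Gamma$, and that $DG(D^2U)=A$.

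\step3 \emph{Gluing.} Let $s(M):=\dist(M,\Gamma)/|M|$. Take a cutoff $\chi_1\in\mathcal C_c^\infty(\Theta)$ equal to $1$ near $I_n$. For small $s_0>0$, take a cutoff $\chi_2$ such that
\[
\chi_2=1\text{ near }0,\qquad\chi_2=0\text{ on }[s_0,\infty),\qquad s|\chi_2'(s)|\leq s_0.
\]
This is possible because $1/s$ is not integrable at zero. Put $\overline\chi(M):=\chi_1(\vartheta(M))\chi_2(s(M))$, extended by zero, and
\[
F_n:=(1-\overline\chi)F_0+\overline\chi\,G.
\]
On the support of $\overline\chi$, we have
\[
|G-F_0|\leq C_n\,s|M|,\qquad|D\overline\chi|\leq\frac{C_n+2s_0/s}{|M|},\qquad|DG-A|\leq C_ns_0,
\]
where $A$ is taken at a nearest point of $\Gamma$ and rotated accordingly. So, almost everywhere, $DF_n$ is within $C_ns_0$ of a convex combination of $DF_0$ and a rotation of $A$. For small $s_0=s_0(n)$, this gives ellipticity constants independent of $n$. Assertion 2 holds by construction.

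Off the axis, $F_n(D^2U)=0$. At a point of the axis, no $\mathcal C^2$ function touches $U$ from either side, since $a<2$ and $g$ takes both signs. This proves Assertion 1.
\end{proof}

\section{The linearized equation}\label{sec_linear}

By an \emph{$L$-solution} we mean a continuous function that is smooth off the axis and satisfies $Lw=0$ there. With $t=\log r$, formulas \eqref{hessE} and \eqref{sums} give
\[
L=r^{-2}\big(\partial_t^2+c\,\partial_t-\mathcal L\big)+\sum_l\partial_{y_l}^2,
\]
where
\[
\mathcal L:=-\partial_\theta^2-3\nu\cot3\theta\,\partial_\theta+\mathcal V(\theta),\qquad\mathcal V(\theta):=-\sum_j\frac{c_j}{4\sin^2\theta_j}J_j^2.
\]

Since $c\geq3$, we have $L|x|^{-1}=(1-c)|x|^{-3}<0$. Adding small multiples of $\pm|x|^{-1}$ shows two things. First, $L$-solutions belong to $S$ across the axis. Second, they are determined by their boundary values.

Differentiating $G(D^2v)=0$ along the family $v=e^sU(e^\xi z+z_0)$, with $\xi$ skew-symmetric, we find that
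\begin{equation}\label{jacobi}
U,\qquad U_{x_i},\qquad\xi z\cdot DU
\end{equation}
satisfy $Lw=0$ where $\theta\in\Theta$. By continuity, they are $L$-solutions.

\subsection{The spectrum}

Let $\mathcal E_\tau$ be the space of solutions to $Lw=0$ in $\R^5\setminus\{0\}$ that are homogeneous of degree $\tau$.

\begin{Proposition}\label{spectrum}
For large $N$, all exponents of $\partial_t^2+c\,\partial_t-\mathcal L$ are real, and the nonnegative ones produce no powers of $t$ in Lemma \ref{Kon}. Moreover:
\begin{enumerate}
\item $\bigoplus_{0\leq\tau\leq a-1}\mathcal E_\tau$ is spanned by $1,U_{x_1},\dots,U_{x_5}$;
\item $\bigoplus_{0\leq\tau<a}\mathcal E_\tau$ has dimension $d_k+6$;
\item $\mathcal E_a$ is spanned by $U$ and the functions $\xi x\cdot DU$, $\xi\in\mathfrak{so}(5)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We split the proof into five steps.

\step1 \emph{Reduction to a quadratic form.} Set
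\[
m(\theta):=Z_N^{-1}\sin3\theta\,\exp\Big(3N\int_{\pi/6}^\theta\chi(s)\cot3s\,ds\Big),\qquad d\mu:=9(1+\nu)m\,d\theta,
\]
where $Z_N$ makes $\mu$ a probability measure. The exponent has a unique maximum at $\pi/6$. So $\mu$ converges weakly to the Dirac mass at $\pi/6$ as $N\to\infty$.

The measure $m\,d\theta\,dO$ is a smooth positive density on $S^4$. Since $m'/m=3\nu\cot3\theta$, the operator $\mathcal L$ is self-adjoint and nonnegative with respect to it.

Suppose that $(\tau^2+c\tau-\mathcal L)\psi=0$ with $\psi\neq0$. Pairing with $\psi$ gives a quadratic equation for $\tau$ with positive discriminant, so $\tau$ is real. A power of $t$ would require
\[
(\tau^2+c\tau-\mathcal L)\psi_1=-(2\tau+c)\psi
\]
for some $\psi_1$ and some such $\psi$. Pairing with $\psi$ excludes this when $\tau\geq0$.

We regard functions on $S^4$ as functions of $\theta$ with values in $L^2(SO(3)/V)$. In this proof, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to that space. The quadratic form of $\mathcal L-\tau^2-c\tau$ is
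\[
Q_\tau(\psi):=\int_0^{\pi/3}\Big(\|\psi'\|^2+\langle\mathcal V\psi,\psi\rangle-(\tau^2+c\tau)\|\psi\|^2\Big)m\,d\theta.
\]
Its eigenvalues are continuous and strictly decreasing in $\tau\geq0$, and nonnegative at $\tau=0$. Therefore its index equals $\sum_{0\leq s<\tau}\dim\mathcal E_s$, and its nullity equals $\dim\mathcal E_\tau$.

\step2 \emph{A sharp Poincar\'e inequality.} Put $\overline\psi:=\int\psi\,d\mu$ and $\Var\psi:=\int\|\psi-\overline\psi\|^2d\mu$. We claim that
\begin{equation}\label{poincare}
\Var\psi\leq\int\|\psi'\|^2m\,d\theta,
\end{equation}
with equality only if $\psi'=g'\psi_0$ for a fixed vector $\psi_0$.

The argument is standard; compare \cite{Chen}. Since $(mg')'=-9(1+\nu)mg$, we have $\int_0^\theta g\,d\mu=m|g'|$ and $\int g\,d\mu=0$. By the Cauchy--Schwarz inequality,
\begin{align*}
\Var\psi&=\iint_{s<t}\|\psi(t)-\psi(s)\|^2\,d\mu(s)\,d\mu(t)\\
&\leq\int\frac{\|\psi'(\theta)\|^2}{|g'(\theta)|}\iint_{s<\theta<t}\big(g(s)-g(t)\big)\,d\mu(s)\,d\mu(t)\,d\theta.
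\end{align*}
The inner double integral equals $\int_0^\theta g\,d\mu=m|g'|$. This proves the claim, including the case of equality.

\step3 \emph{The symmetric top.} As $N\to\infty$ and $\theta\to\pi/6$,
\[
\frac{c_0}\nu,\ \frac{c_1}\nu\longrightarrow\frac{3(a-1)}{2a},\qquad\frac{c_2}\nu\longrightarrow\frac{3(4-a)}a.
\]
Hence the coefficients of $a\mathcal V/(9(1+\nu))$ converge to those of
\[
\mathcal T:=-\frac{a-1}6\big(J_0^2+J_1^2\big)-\frac{4-a}{12}J_2^2.
\]

In the representation of spin $l$, we have $-\sum_jJ_j^2=l(l+1)$, and $-J_2^2=i^2$ on the vector of weight $i$. The $V$-invariant vectors have a basis with one element for each even $i$ with $0<i\leq l$, and one more, with $i=0$, when $l$ is even. By the Peter--Weyl theorem, the eigenvalues of $\mathcal T$ on $L^2(SO(3)/V)$ are
\[
t_{l,i}=\frac{a-1}6\,l(l+1)+\frac{2-a}4\,i^2,
\]
and each admissible pair $(l,i)$ contributes multiplicity $2l+1$. In particular,
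\[
t_{0,0}=0,\qquad t_{2,0}=a-1,\qquad t_{2,2}=1,\qquad t_{3,2}=a,
\]
and $t_{l,i}>a$ when $l\geq4$ and $i\geq2$. For $j\geq2$, the number $t_{2j,0}-a$ has the sign of $a-1-\gamma_{j-1}$. By A\ref{A1}, it is negative for $j\leq k$ and positive for $j>k$. Counting with multiplicity, $\mathcal T$ has
\begin{equation}\label{count}
\begin{gathered}
6\text{ eigenvalues }\leq a-1,\qquad7\text{ eigenvalues equal to }a,\\
5+\sum_{j=0}^k(4j+1)=d_k+6\text{ eigenvalues }<a.
\end{gathered}
\end{equation}

\step4 \emph{Comparison of $Q_\tau$ with $\mathcal T$.} Let $\omega_N(\theta)$ be the least of the three ratios between the coefficients of $a\mathcal V/(9(1+\nu))$ and those of $\mathcal T$. By Lemma \ref{coeff}, $\omega_N$ is bounded below by a positive constant independent of $N$. It tends to $1$ as $N\to\infty$ and $\theta\to\pi/6$. Hence $\int\omega_N^{-1}d\mu\to1$. Given $\epsilon>0$, the Cauchy--Schwarz inequality yields, for large $N$,
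\[
a\int\langle\mathcal V\psi,\psi\rangle m\,d\theta\geq\int\omega_N\langle\mathcal T\psi,\psi\rangle\,d\mu\geq(1-\epsilon)\langle\mathcal T\overline\psi,\overline\psi\rangle.
\]
For $0\leq\tau\leq a$, identity \eqref{aac} gives $\tau^2+c\tau\leq9(1+\nu)\tau/a$. Together with \eqref{poincare}, this implies
\begin{equation}\label{lower}
aQ_\tau(\psi)\geq(a-\tau)\Var\psi+\big\langle\big((1-\epsilon)\mathcal T-\tau\big)\overline\psi,\overline\psi\big\rangle.
\end{equation}

Take $\tau\in\{a-1,a\}$. Choose $\epsilon$ so small that $(1-\epsilon)t_{l,i}>\tau$ whenever $t_{l,i}>\tau$. Suppose that $\psi$ is smooth, $Q_\tau(\psi)\leq0$, and $\overline\psi$ is orthogonal to the eigenvectors of $\mathcal T$ with eigenvalue at most $\tau$. Then \eqref{lower} gives $\overline\psi=0$, and $\psi=0$ if $\tau=a-1$. If $\tau=a$, then
\[
0\geq Q_a(\psi)=\Big(\int\|\psi'\|^2m\,d\theta-\Var\psi\Big)+\int\langle\mathcal V\psi,\psi\rangle m\,d\theta.
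\]
Both terms are nonnegative, so both vanish. Thus $\psi$ is independent of $O$ and is a multiple of $g$. In view of \eqref{count},
\begin{equation}\label{upper}
(\text{index}+\text{nullity})(Q_{a-1})\leq6,\qquad(\text{index}+\text{nullity})(Q_a)\leq d_k+14.
\end{equation}

Conversely, let $\psi_0$ lie in the span of the eigenvectors of $\mathcal T$ with eigenvalue less than $a$. Since $\mu$ concentrates at $\pi/6$, where $\chi$ is locally equal to $1$,
\[
aQ_a(\chi\psi_0)\longrightarrow\langle(\mathcal T-a)\psi_0,\psi_0\rangle\qquad\text{as }N\to\infty.
\]
The convergence is uniform for $\|\psi_0\|=1$. So the index of $Q_a$ is at least $d_k+6$ for large $N$.

\step5 \emph{Conclusion.} The six functions in Assertion 1 are linearly independent solutions, so that assertion follows from \eqref{upper}.

As an $SO(3)$-module, $\mathfrak{so}(5)$ is the sum of $\mathfrak{so}(3)$ and an irreducible module of dimension seven. Since $U$ is not radial, the functions $\xi x\cdot DU$ span a space of dimension seven. They vanish where $U$ attains its maximum on $S^4$, so $U$ is not among them. Hence the nullity of $Q_a$ is at least $8$. By Step 4, the index is exactly $d_k+6$ and the nullity is exactly $8$.
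\end{proof}

From now on, $N$ is fixed.

\subsection{Expansion at the axis}

Define
\[
\mathcal N:=\big\{\ell+sU+\xi z\cdot DU:\ \ell\text{ affine},\ s\in\R,\ \xi\in\mathfrak{so}(d)\big\}.
\]
This space contains the products $y_lU_{x_i}$.

By Proposition \ref{spectrum}, we can choose homogeneous functions $w_1,\dots,w_{d_k}$ of $x$ that, together with $1,x_1,\dots,x_5$, form a basis of $\bigoplus_{0\leq\tau<a}\mathcal E_\tau$. We take $w_i=U_{x_i}$ for $i\leq5$. The degrees $\tau_i$ of the $w_i$ lie in $[a-1,a)$. Let $\mathcal W$ be their span. We identify $\mathcal W$ with $\R^{d_k}$ through this basis, and write $|\cdot|$ for the Euclidean norm. Note that $\mathcal N\cap\mathcal W=\{0\}$.

\begin{Proposition}\label{expansion}
There exist $\sigma_0,C>0$ and a bounded linear projection $\Pi:\mathcal C(\overline B_{1/2})\to\mathcal N\oplus\mathcal W$ such that every $L$-solution $h$ in $B_1$ satisfies
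\begin{equation}\label{decay}
\|h-\Pi h\|_r\leq Cr^{a+\sigma_0}\|h\|_{1/2}\qquad\text{for }0<r\leq\tfrac12.
\end{equation}
\end{Proposition}

\begin{proof}
Choose $\sigma_0<2-a$ so that there are no exponents in $(a,a+\sigma_0]$ or in $(a-1,a-1+\sigma_0]$. Normalize $\|h\|_{1/2}\leq1$.

Differences of $y$-translates of $h$ are $L$-solutions, so they belong to $S$. We iterate the H\"older estimate on difference quotients, as in \cite[Lemma 5.6 and Corollary 5.7]{CC}. This shows that the $y$-derivatives of $h$ of order at most three are bounded in $B_{1/4}$. Consequently,
\[
|h(x,y)-h(x,0)-y\cdot D_yh(x,0)|\leq C|y|^2.
\]
Moreover, $h(\cdot,0)$ and each $h_{y_l}(\cdot,0)$ are bounded functions on a punctured ball of $\R^5$, and their images under $L$ are bounded.

Multiply them by a cutoff in $r$ and apply Lemma \ref{Kon}, with $\tau_1<0$ close to zero. Take $\tau_2=a+\sigma_0$ for $h(\cdot,0)$, and $\tau_2=a-1+\sigma_0$ for $h_{y_l}(\cdot,0)$. Local elliptic estimates on the cylinder provide the hypotheses of the lemma, and turn its conclusion into a pointwise bound. By Proposition \ref{spectrum},
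\[
h(x,0)=h_0(x)+O(|x|^{a+\sigma_0}),\qquad h_{y_l}(x,0)=h_l(x)+O(|x|^{a-1+\sigma_0}),
\]
where $h_0\in\mathcal N\oplus\mathcal W$ and $h_l\in\operatorname{span}\{1,U_{x_1},\dots,U_{x_5}\}$, with bounded coefficients.

Then $\Pi h:=h_0+\sum_ly_lh_l$ belongs to $\mathcal N\oplus\mathcal W$ and satisfies \eqref{decay}. This property determines $\Pi h$, because elements of $\mathcal N\oplus\mathcal W$ are sums of homogeneous functions of degree at most $a$. So $\Pi$ is linear, bounded with respect to $\|\cdot\|_{1/2}$, and the identity on $\mathcal N\oplus\mathcal W$. It has finite rank, and the Hahn--Banach theorem extends it to $\mathcal C(\overline B_{1/2})$.
\end{proof}

We write $\Pi=\Pi_{\mathcal N}+\Pi_{\mathcal W}$ for the two components.

\section{Persistence of the singularity}\label{sec_nonlinear}

In this section, the classes $S_\delta$ refer to the operator $F=F_n$. We say that a statement holds \emph{for suitable $(n,\eta,\delta)$} if it holds for all large $n$, all small $\eta>0$ depending on $n$, and all small $\delta>0$ depending on $n$ and $\eta$.

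\subsection{Approximation by the linearized equation}

\begin{Proposition}[Approximation Lemma]\label{approx}
Let $\epsilon>0$ and $R\geq1$, and let $h_*$ be an $L$-solution in $\R^d$. For suitable $(n,\eta,\delta)$, the following hold.
\begin{enumerate}
\item If $v\in S_\delta(B_1)$ and $\|v-U\|_1\leq\eta$, there is an $L$-solution $h$ in $B_1$ with $|h|\leq\eta$ and $\|v-U-h\|_{1/2}\leq\epsilon\eta$.
\item If $v\in S_\delta(B_R)$ and $|v-U-\eta h_*|\leq\delta$ on $\partial B_R$, then $\|v-U-\eta h_*\|_R\leq\epsilon\eta$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Suppose that Assertion 1 fails. Then there are counterexamples along a sequence $n\to\infty$, a sequence $\eta\to0$ for each $n$, and a sequence $\delta\to0$ for each $(n,\eta)$. For each counterexample, $w:=(v-U)/\eta$ satisfies $|w|\leq1$. On $B_{1/2}$, it is at distance at least $\epsilon$ from every $L$-solution in $B_1$ that is bounded by $1$. Both properties pass to locally uniform limits. We take three such limits.

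\step1 Let $\delta\to0$. By the H\"older estimate, a subsequence of the functions $v$ converges locally uniformly. The limit solves $F_n(D^2v)=0$.

Indeed, suppose that a smooth $\phi$ touches the limit strictly from above, with $F_n(D^2\phi)<0$ in a small ball. For small $\delta$, we have $\mathcal M^+(D^2(v-\phi))\geq-f$ in that ball. Since $\|f\|_{L^d}\to0$, the ABP estimate contradicts the strict touching. The other inequality is symmetric.

\step2 Let $\eta\to0$. Now $v$ and $U$ solve the same equation, so $w\in S$, with constants independent of $n$ and $\eta$. A subsequence converges locally uniformly to some $w^{(n)}\in S$.

Near a point off the axis at which $\theta$ is interior to $I_n$, Proposition \ref{operator} gives
\[
\eta^{-1}F_n(D^2U+\eta D^2\phi)\longrightarrow L\phi\qquad\text{uniformly},
\]
for every smooth $\phi$. Testing $v$ with $U+\eta\phi$ shows that $Lw^{(n)}=0$ there, in the viscosity sense.

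\step3 Let $n\to\infty$. A subsequence converges to some $w\in S$, which solves $Lw=0$ outside the closed null set
\[
\Sigma:=\{x=0\}\cup\{\theta\notin\Theta\}.
\]
Suppose that a smooth $\phi$ touches $w$ strictly from above at a point off the axis, with $L\phi<0$ in a small ball. In that ball, $\mathcal M^+(D^2(w-\phi))$ is at least $-C$ everywhere, and at least $0$ outside $\Sigma$. So it is bounded below by $-f$, for continuous functions $f\geq0$ of arbitrarily small $L^d$ norm. The ABP estimate gives a contradiction. The other inequality is symmetric.

Thus $w$ is a viscosity solution off the axis, where the coefficients are smooth. It is therefore an $L$-solution bounded by $1$, which is a contradiction.

\medskip
For Assertion 2, we take the same three limits in $B_R$. The global continuity estimate makes each of them uniform on $\overline B_R$. The final limit is an $L$-solution equal to $h_*$ on $\partial B_R$. Hence it equals $h_*$, which is again a contradiction.
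\end{proof}

\subsection{The renormalization step}

For $v\in\mathcal C(\overline B_1)$, define its \emph{unstable component} by
\[
\pi(v):=\Pi_{\mathcal W}(v-U).
\]
Fix $\epsilon_0>0$ so small that the following holds for every $\eta>0$: if $v=U+w+q$, with $w\in\mathcal W$ and $\|q\|_1\leq3\epsilon_0\eta$, then
\begin{equation}\label{box}
|\pi(v)-w|\leq\eta/2\qquad\text{and}\qquad\|v-U-\pi(v)\|_1\leq\eta.
\end{equation}
We call $v$ \emph{admissible} if $|\pi(v)|\leq\eta$ and $\|v-U-\pi(v)\|_1\leq\eta$. In that case $\|v-U\|_1\leq C_1\eta$, for a fixed constant $C_1$.

Let $Tw(z):=\rho^{-a}w(\rho z)$. We fix $\rho\in(0,1/2)$ so small that
\[
CC_1\rho^{\sigma_0}\leq\epsilon_0/2\qquad\text{and}\qquad\rho^{\tau_i-a}\geq2\quad\text{for every }i,
\]
where $C$ is the constant in \eqref{decay}. Then $TU=U$, and $T$ preserves $\mathcal N$. On $\mathcal W$, it is diagonal with entries at least $2$.

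Choose $\ell$, $s$ and $\xi$, depending linearly on $\Pi_{\mathcal N}(v-U)$, such that
\[
T\Pi_{\mathcal N}(v-U)=\ell+sU+\xi z\cdot DU.
\]
Define
\[
\mathcal Rv(z):=e^{-s}(Tv-\ell)(e^{-\xi}z).
\]
The map $\mathcal R$ is continuous from $\mathcal C(\overline B_1)$ to itself.

\begin{Proposition}\label{onestep}
For suitable $(n,\eta,\delta)$, every admissible $v\in S_\delta(B_1)$ satisfies $\mathcal Rv\in S_\delta(B_1)$ and
\[
|\pi(\mathcal Rv)-T\pi(v)|\leq\eta/2,\qquad\|\mathcal Rv-U-\pi(\mathcal Rv)\|_1\leq\eta.
\]
Moreover, $|s|\leq C\eta$, with $C$ independent of $(n,\eta,\delta)$.
\end{Proposition}

\begin{proof}
Put $w:=v-U$. Since $\|w\|_1\leq C_1\eta$, we have $|s|+|\xi|\leq C\eta$.

The operators $F_n(M)\pm\delta|M|$ are homogeneous and rotationally invariant. In passing from $v$ to $\mathcal Rv$, the $L^p$ norm of $f$ is multiplied by at most $e^{|s|}\rho^{2-a-d/p}$. By A\ref{A1}, this factor is less than $1$ for small $\eta$. Hence $\mathcal Rv\in S_\delta(B_1)$.

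Let $\epsilon>0$, and apply Assertion 1 of Proposition \ref{approx} with $C_1\eta$ in place of $\eta$. We obtain an $L$-solution $h$ with $|h|\leq C_1\eta$ and $\|w-h\|_{1/2}\leq\epsilon C_1\eta$. By \eqref{decay}, the function $q:=T(w-\Pi w)$ satisfies
\[
\|q\|_1\leq CC_1\rho^{\sigma_0}\eta+C'\rho^{-a}\epsilon\eta\leq\epsilon_0\eta,
\]
provided that $\epsilon$ is fixed small enough. By the definition of $\ell$, $s$ and $\xi$,
\[
Tv-\ell=U+sU+\xi z\cdot DU+T\pi(v)+q.
\]
Recall that $U\in\mathcal C^1$ and that $\mathcal W$ is a finite-dimensional space of continuous functions. Composing with $e^{-\xi}$ and multiplying by $e^{-s}$ therefore gives
\[
\mathcal Rv=U+T\pi(v)+\widetilde q,\qquad\|\widetilde q\|_1\leq2\epsilon_0\eta+o(\eta).
\]
For small $\eta$, the conclusion follows from \eqref{box}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main2}]
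We work in a large ball and rescale at the end.

\step1 \emph{The boundary data.} Set
\[
h_*(x,y):=\sum_{i=6}^{d_k}y_{i-5}\,w_i(x).
\]
This is an $L$-solution, and it vanishes when $k=1$. Fix $K\geq1$ with $\|h_*\|_1\leq\epsilon_0K$, and put $R:=4K+4$. Choose $(n,\eta,\delta)$ so that Proposition \ref{onestep} holds, and so that Assertion 2 of Proposition \ref{approx} holds for $h_*/K$ with $\epsilon=\epsilon_0$. The number $\eta$ will also satisfy finitely many further smallness conditions, independent of the solution.

Let $v\in S_\delta(B_R)$ satisfy $|v-U-\eta h_*/K|\leq\delta$ on $\partial B_R$. Then
\begin{equation}\label{initial}
\|v-U-\eta h_*/K\|_R\leq\epsilon_0\eta.
\end{equation}

\step2 \emph{Translations realize the unstable modes.} Fix $y''\in\R^{d-d_k}$ with $|y''|\leq1$. Let $D$ be the open ball of radius $2$ in $\R^{d_k}$. For $\zeta=(\zeta',\zeta'')\in\overline D$, with $\zeta'\in\R^5$, put
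\[
z_\zeta:=(\eta\zeta',K\zeta'',y'')\in B_{R/2},\qquad v_0^\zeta(z):=v(z_\zeta+z).
\]
Then $v_0^\zeta\in S_\delta(B_1)$. Uniformly for $z\in\overline B_1$ and $\zeta\in\overline D$,
\begin{align*}
U(z_\zeta+z)&=U(z)+\eta\sum_{i\leq5}\zeta_iw_i(x)+o(\eta),\\
\frac\eta Kh_*(z_\zeta+z)&=\eta\sum_{i\geq6}\zeta_iw_i(x)+\frac\eta Kh_*(z)+o(\eta).
\end{align*}
By \eqref{initial} and \eqref{box}, for small $\eta$ we obtain
\begin{equation}\label{start}
|\pi(v_0^\zeta)-\eta\zeta|\leq\eta/2,\qquad\|v_0^\zeta-U-\pi(v_0^\zeta)\|_1\leq\eta.
\end{equation}

\step3 \emph{The degree argument.} Let $v_j^\zeta:=\mathcal R^jv_0^\zeta$ and $\pi_j(\zeta):=\pi(v_j^\zeta)$. Each $\pi_j:\overline D\to\R^{d_k}$ is continuous. Consider the nested open sets
\[
D_j:=\{\zeta\in D:\ |\pi_i(\zeta)|<\eta\ \text{ for }0\leq i\leq j\}.
\]
Let $\zeta\in\overline{D_j}$. By \eqref{start}, Proposition \ref{onestep} and induction, the functions $v_i^\zeta$ with $i\leq j$ are admissible and belong to $S_\delta(B_1)$. Moreover,
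\begin{equation}\label{expand}
|\pi_{i+1}(\zeta)-T\pi_i(\zeta)|\leq\eta/2\qquad\text{for }0\leq i\leq j.
\end{equation}

By \eqref{start}, we have $|\pi_0|>\eta$ on $\partial D$, and the Brouwer degree $\deg(\pi_0,D,0)$ equals $1$. By excision, $\deg(\pi_0,D_0,0)=1$.

Suppose that $\deg(\pi_j,D_j,0)=1$. At a point of $\partial D_j$, we have $|\pi_i|=\eta$ for some $i\leq j$. Then \eqref{expand} gives $|\pi_{i+1}|\geq3\eta/2$, which forces $i=j$. Hence, on $\partial D_j$,
\[
|\pi_{j+1}-T\pi_j|\leq\eta/2<|T\pi_j|.
\]
Since $T$ has positive determinant on $\mathcal W$, homotopy invariance and excision yield
\[
\deg(\pi_{j+1},D_{j+1},0)=\deg(\pi_{j+1},D_j,0)=\deg(T\pi_j,D_j,0)=1.
\]
Therefore no $D_j$ is empty, and there exists $\zeta\in\bigcap_j\overline{D_j}$.

\step4 \emph{Conclusion.} For this $\zeta$, we have $\|v_j^\zeta-U\|_1\leq C_1\eta$ for every $j$. The function $U$ is not affine. So, for small $\eta$, the quantity $\inf_\ell\|v_j^\zeta-\ell\|_1$ stays between two positive constants.

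By the definition of $\mathcal R$,
\[
\inf_\ell\|v-\ell\|_{L^\infty(B_{\rho^j}(z_\zeta))}=\rho^{aj}\,e^{s_0+\dots+s_{j-1}}\inf_\ell\|v_j^\zeta-\ell\|_1,
\]
where $s_i$ is the coefficient $s$ associated with $v_i^\zeta$. We have $|s_i|\leq C\eta$, and we choose $\eta$ so that $C\eta\leq\sigma\log(1/\rho)$. The left-hand side is then bounded between constant multiples of $\rho^{(a+\sigma)j}$ and $\rho^{(a-\sigma)j}$. By monotonicity in the radius and the boundedness of $v$, these bounds extend to all radii less than $R/2$.

We have found such a point for every $y''$ in the unit ball of $\R^{d-d_k}$. The set of these points therefore projects onto a set containing that ball, and has positive $(d-d_k)$-dimensional measure.

Finally, take
\[
F:=F_n,\qquad\varphi(z):=(U+\eta h_*/K)(Rz).
\]
If $u$ satisfies A\ref{A2} with $\varepsilon$ small enough, then $v(z):=u(z/R)$ satisfies the hypotheses of Step 1. This proves \eqref{rate}.
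\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Choose $a$ and $\sigma>0$ with
\[
\gamma_k<a-1<\gamma_{k-1},\qquad a+\sigma<1+\gamma.
\]
Then $p=d/(1-\gamma)>d/(2-a)$, so A\ref{A1} holds. Let $F$, $\varphi$ and $\varepsilon$ be given by Theorem \ref{main2}. The lower bound in \eqref{rate} shows that no function satisfying A\ref{A2} belongs to $\mathcal C^{1,\gamma}(B_{1/2})$.

It remains to approximate $F$ by a finite Isaacs operator. For $|H|=1$, let
\[
\mathcal K_H:=\{B:\ \lambda I\leq B\leq\Lambda I,\ \tr(BH)\geq F(H)\}.
\]
This set is nonempty because $F\leq\mathcal M^+$. By the minimax theorem, homogeneity and ellipticity,
\[
\min_{B\in\mathcal K_H}\tr(BM)=\sup_{t\geq0}\big[\mathcal M^-(M-tH)+F(tH)\big]\leq F(M),
\]
and equality holds at $M=H$. These functions of $M$ are equi-Lipschitz. Take a sufficiently fine finite net $\{H_\alpha\}$ in the unit sphere. In each $\mathcal K_{H_\alpha}$, take a sufficiently fine finite net $\{\overline A_{\alpha,\beta}\}$, repeating elements so that all the nets have the same size. Then
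\[
\Big|\max_\alpha\min_\beta\tr(\overline A_{\alpha,\beta}M)-F(M)\Big|\leq\frac\varepsilon2|M|\qquad\text{for every }M.
\]
If the quantity in Theorem \ref{main1} is at most $\varepsilon/2$, the solution $u$ satisfies A\ref{A2}. The last assertion follows from Morrey's embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Keep $F$, $\varphi$ and $\varepsilon$ as in the previous proof. Let $\widetilde F$ be the convolution of $F$ with a narrow radial Gaussian on the space of symmetric matrices. It is a real analytic Hessian operator with the same ellipticity constants. We may arrange that
\[
|B_1|^{1/p}\,\|\widetilde F-F\|_{L^\infty}\leq\varepsilon/2.
\]
Let $\mathcal O$ be the open ball of radius $\varepsilon$ about $\varphi$. A solution to $\widetilde F(D^2u)=0$ with boundary values in $\mathcal O$ satisfies A\ref{A2}, with a constant function $f$. This proves Assertion 1.

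Suppose that $v\in\mathcal C^2(\overline B_1)$ has boundary values in $\mathcal O$ and that $\|\widetilde F(D^2v)\|_{L^p}<\varepsilon/2$. Then $v$ satisfies A\ref{A2} with $f=|F(D^2v)|$, which contradicts \eqref{rate}. Assertion 2, with $\varepsilon/2$ in place of $\varepsilon$, follows by the density of $\mathcal C^2(\overline B_1)$ in $W^{2,p}(B_1)$.
\end{proof}

\begin{Remark}
The set $\mathcal O$ contains polynomials, so generic regularity also fails among smooth or analytic boundary data. Theorem \ref{main2} shows further that operators with classical solvability are not dense among homogeneous uniformly elliptic operators, for uniform convergence on the unit sphere. This marks a limit of approximation methods: near $F$, there is no regular model from which to import estimates.
\end{Remark}

\begin{Remark}
The argument says nothing about dimensions three and four. The numbers $\gamma_k$ are the thresholds at which new unstable modes appear in this construction. We do not claim that they are optimal among all operators.
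\end{Remark}

\end{document}
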